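\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\lcm}{lcm}

\begin{document}

\title[The $b$-function of a reflection arrangement]{Positive hyperplanes, nested sets, and the Bernstein--Sato polynomial of a reflection arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Bernstein--Sato polynomial, multiplicities included, of the arrangement of reflecting hyperplanes of any complex reflection group. For the symmetric groups this proves the formula for the Vandermonde determinant conjectured by Bapat and Walters.
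\end{abstract}

\maketitle

\section{Introduction}

This paper gives a closed formula for the Bernstein--Sato polynomial $b_f(s)$ of the product $f$ of the linear forms defining the reflecting hyperplanes of a complex reflection group $W$. The set of roots of $b_f$ was known. To our knowledge the multiplicities were open even for the symmetric groups, where $f$ is the Vandermonde determinant and Bapat and Walters \cite{BaWa} conjectured the answer.

Precise definitions are in Section 2. Let $\A$ be any arrangement of linear hyperplanes in a complex vector space $V$, with reduced equation $f$. For a flat $X$ we write $r_X$ for its codimension and $n_X$ for the number of hyperplanes containing it. We call a dense (that is, irreducible) flat $X$ \emph{$\alpha$-resonant} if $\alpha n_X$ is an integer and $\alpha n_X \geq r_X$. We call a flat $J$ \emph{solid} if for any two vectors outside $J$ some hyperplane of $\A$ through $J$ contains neither of them. If $J$ belongs to a nested set $S$ of dense flats, $J^+$ denotes the intersection of the members of $S$ strictly containing $J$, and $J^+=V$ if there are none.

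\begin{theorem} \label{bounds}
Let $0<\alpha \leq 1$ and let $\mu \geq 0$ be the multiplicity of $-\alpha$ as a root of $b_f$.
\begin{itemize}
\item[(a)] $\mu$ is at most the largest size of a nested set of $\alpha$-resonant flats.
\item[(b)] Let $S$ be a nested set of $\alpha$-resonant flats. Suppose that each $J \in S$ with $J^+ \neq V$ is solid and satisfies $\alpha(n_J-n_{J^+}) \geq r_J-r_{J^+}$. Then $\mu \geq |S|$.
\end{itemize}
In particular, the roots of $b_f$ in $[-1,0)$ are exactly the numbers $-j/n_X$ with $X$ dense and $j$ an integer such that $r_X \leq j \leq n_X$.
\end{theorem}

For a reflection arrangement the dense flats correspond to the irreducible parabolic subgroups, and the conditions in (b) turn out to be automatic. The two bounds therefore agree, and a known symmetry of $b_f$ accounts for the remaining roots. Put
$$\beta_{r,N}(s)=\prod_{j=r}^{2N-r}\left(s+\frac{j}{N}\right).$$

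\begin{theorem} \label{main}
Let $\A$ be the reflection arrangement of a complex reflection group $W$, and write $b_W=b_f$. Then
$$b_W(s)=\lcm_{S \ \mathrm{nested}} \ \prod_{X \in S} \beta_{r_X,n_X}(s).$$
Equivalently, $b_{W_1 \times W_2}=b_{W_1}b_{W_2}$, and if $W$ is irreducible of rank $r$ with $N$ reflecting hyperplanes then
$$b_W=\beta_{r,N} \cdot \lcm_{W'} b_{W'},$$
where $W'$ runs over the proper parabolic subgroups.
\end{theorem}

The proof does not use the classification of reflection groups. Its strategy resembles that of the calculation by Griffeth and Juteau \cite{GrJu} of the support of the spherical module of a rational Cherednik algebra. They detect the support by the poles of one function, note that these poles lie on ``positive'' hyperplanes in the parameter space, and identify each hyperplane where it meets a positive cone on which the problem is tractable. Here we give each hyperplane $H \in \A$ its own exponent $u_H$, and our one function is the twisted de Rham class of the volume form. The poles that concern us lie on the hyperplanes $r_X+\sum_{H \supseteq X} u_H=0$. We move along an intersection of these until we reach the cone where all the left-hand sides are non-negative, and there a vanishing theorem of Esnault and Viehweg applies. That theorem concerns only coherent sheaves, so its conclusion is still available at the exponents we started from.

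We turn to earlier results. Bapat and Walters obtained upper and lower bounds for the Vandermonde determinant, the lower one from Opdam's formula \cite{Opd} for the $b$-function of the discriminant on $V/W$. Saito \cite{Sai} found the multiplicity of the root $-1$ for all arrangements and computed $b_f$ for many small arrangements of rank three. The work of Maisonobe \cite{Mai} and Bath \cite{Bat} gives the set of roots for free arrangements, and Bath proved the last sentence of Theorem \ref{bounds} for tame arrangements. Walther \cite{Wal} showed that for general arrangements $b_f$ is not determined by the intersection lattice. The case $j=r_X$ of the last sentence of Theorem \ref{bounds} is the $n/d$ conjecture of Budur, Musta\c{t}\u{a} and Teitler \cite{BMT}. We recall a recent announcement of a proof of that conjecture by Davis and Yang, using multivariate $V$-filtrations. We have not been able to compare the arguments, and we claim no priority for that case.

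Several ingredients of the proof are also not ours. Part (a) of Theorem \ref{bounds} is the argument of Kashiwara \cite{Kas} and Lichtin \cite{Lic}, with the multiplicities recorded. Twisted logarithmic complexes on blow-ups of arrangements go back to \cite{ESV}, and roots of $b_f$ are detected by non-vanishing cohomology classes in \cite{BSY}. Shi and Zuo \cite{ShZu} varied the exponents in their work on the $n/d$ conjecture, and the relation between nested sets and the matroid polytope behind Lemma \ref{cone} is studied in \cite{FeSt}.

\section{Notation}

\subsection{Arrangements} Let $V$ be a complex vector space of dimension $n$ and let $\A$ be a finite set of linear hyperplanes in $V$. Fix a linear form $\ell_H$ with kernel $H$ for each $H \in \A$ and put $f=\prod \ell_H$. A \emph{flat} is an intersection of members of $\A$; we count $V$ as a flat. Let $\A_X$ be the set of hyperplanes containing $X$, so that $n_X=|\A_X|$. For a vector $u=(u_H)_{H \in \A}$ we write
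$$u(X)=\sum_{H \in \A_X} u_H \quad \text{and} \quad |u|=\sum_{H \in \A} u_H,$$
and $\one$ is the vector with all entries $1$.

A non-empty family of non-zero linear forms is \emph{connected} if it cannot be split into two non-empty parts whose spans meet only in $0$. A flat $X$ is \emph{dense} if the forms $\ell_H$ with $H \in \A_X$ are connected. Every $\A_X$ is in a unique way a disjoint union of sets $\A_{X_i}$ with $X_i$ dense and $r_X=\sum r_{X_i}$. The $X_i$ are the \emph{components} of $X$, and any connected subfamily of $\A_X$ lies in one of the $\A_{X_i}$.

\subsection{Nested sets} \label{nested} A set $S$ of dense flats is \emph{nested} if any pairwise incomparable members of $S$ are the components of their intersection. Thus two members $I,J$ are either comparable or have $\A_I \cap \A_J=\emptyset$. For $J \in S$ the components of $J^+$ belong to $S$, and the set
$$\A_J^\circ=\A_J \setminus \A_{J^+}$$
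is not empty. For $X \in S$ we have
\begin{equation} \label{partition}
\A_X=\bigsqcup_{J \in S, \, J \supseteq X} \A_J^\circ \quad \text{and} \quad r_X=\sum_{J \in S, \, J \supseteq X} (r_J-r_{J^+}).
\end{equation}
In particular the linear functions $u \mapsto u(X)$ for $X \in S$ are linearly independent.

\subsection{The Bernstein--Sato polynomial} \label{bfunction} Let $\DD$ be the ring of polynomial differential operators on $V$. Then $b_f$ is the monic generator of the ideal of all $b \in \CC[s]$ with $b(s)f^s \in \DD[s]f^{s+1}$. Its roots are negative rational numbers \cite{Kas}. For a flat $X$, the Bernstein--Sato polynomial of the arrangement $\A_X$ in $V/X$ is the local $b$-function of $f$ at a general point of $X$, so it divides $b_f$.

Reflection arrangements are free by Terao's theorem \cite{Ter}, and Narv\'aez Macarro \cite{Nar} proved that for a free arrangement
\begin{equation} \label{symmetry}
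b_f(-s-2)=\pm b_f(s).
\end{equation}

\subsection{The wonderful model} \label{model} Suppose that $0$ is a flat; passing to a quotient of $V$ achieves this without changing $b_f$. Choose $\lambda \in V^*$ that does not vanish identically on any non-zero flat. In $\PP(V \oplus \CC)$ consider the closures of the members of $\A$, the hyperplane $\lambda=1$, and the hyperplane at infinity. By the choice of $\lambda$, the last two are the only new dense flats.

Let $Y$ be the smooth projective variety obtained by blowing up the dense flats in order of increasing dimension. It contains the affine variety $U=\{x \in V \mid f(x) \neq 0, \ \lambda(x) \neq 1\}$. By De Concini and Procesi \cite{DCP}, the complement of $U$ is a simple normal crossing divisor
$$D=D_1+D_\infty+\sum_{X \ \mathrm{dense}} D_X,$$
and an intersection $\bigcap_{X \in S} D_X$ is non-empty exactly when $S$ is nested. In that case it is irreducible, and removing from it the other components of $D$ leaves a product of complements of non-empty projective arrangements, which is affine.

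The function $\ell_H$ vanishes to order $1$ along $D_X$ if $H \in \A_X$, and to order $0$ otherwise. The volume form $dx$ of $V$, as a rational section of $\Omega^n_Y(\log D)$, has divisor
\begin{equation} \label{volume}
D_1-nD_\infty+\sum_X r_X D_X.
\end{equation}

\subsection{Twisted logarithmic complexes} Let $R$ be a commutative $\CC$-algebra and let $u \in R^{\A}$. Put
$$\Phi_u=(1-\lambda)^{-1/2}\prod_{H \in \A} \ell_H^{u_H} \quad \text{and} \quad \nabla_u=d+(d\log \Phi_u) \wedge.$$
The residues of $d \log \Phi_u$ along $D_X$, $D_1$ and $D_\infty$ are $u(X)$, $-\frac12$ and $\frac12-|u|$. For a divisor $E=\sum e_iD_i$ supported on $D$, let $K_u(E)$ be the complex of Zariski sheaves
$$\Omega_Y^\bullet(\log D)(-E) \otimes_\CC R$$
with differential $\nabla_u$. Its \emph{exponent} along $D_i$ is the sum of $e_i$ and the residue along $D_i$. The following lemma is standard.

\begin{lemma} \label{homotopy}
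The exponent $\nu$ of $K_u(E)$ along $D_i$ annihilates the kernel and the cokernel of each map $\HH^k(K_u(E+D_i)) \to \HH^k(K_u(E))$.
\end{lemma}
\begin{proof}
Let $z$ be a local coordinate defining $D_i$. Contraction $\iota$ with $z\partial_z$ is well defined on the quotient $K_u(E)/K_u(E+D_i)$, independently of the coordinates. Cartan's formula gives $\iota\nabla_u+\nabla_u\iota=\nu$ on this quotient, so $\nu$ kills its hypercohomology.
\end{proof}

We will use the following theorem of Esnault and Viehweg \cite[Theorem 6.2]{EsVi}.

\begin{theorem} \label{vanishing}
Let $Z$ be a smooth projective variety and let $\Delta=\sum \Delta_i$ be a simple normal crossing divisor with affine complement. Let $\mathcal{L}$ be a line bundle with $\mathcal{L}^N \cong \OO_Z(\sum a_i\Delta_i)$, where $0<a_i<N$ for all $i$. Then
$$H^q(Z,\Omega_Z^p(\log \Delta) \otimes \mathcal{L}^{-1})=0 \quad \hbox{for $p+q \neq \dim Z$.}$$
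\end{theorem}

Suppose $u$ is rational and $K_u(E)$ has exponents $\nu_i$. For sufficiently divisible $N$ the function $\Phi_u^N$ is rational, and its divisor gives an isomorphism
\begin{equation} \label{root}
\OO_Y(E)^N \cong \OO_Y\left(\sum N\nu_iD_i\right).
\end{equation}
So Theorem \ref{vanishing} applies to $\OO_Y(E)$ as soon as all $\nu_i$ lie in the open interval $(0,1)$.

\subsection{Reflection groups} Let $W \subseteq \mathrm{GL}(V)$ be a finite group generated by reflections, let $\A$ be its set of reflecting hyperplanes, and fix an invariant Hermitian inner product. A \emph{root} is a non-zero vector orthogonal to a member of $\A$. By Steinberg's theorem the pointwise stabilizer $W_X$ of a flat $X$ is a reflection group with arrangement $\A_X$. These are the \emph{parabolic subgroups}.

\begin{lemma} \label{reflection}
\begin{itemize}
\item[(a)] A flat $J \neq V$ is dense if and only if $W_J$ acts irreducibly on $J^\perp$, and then $J$ is solid.
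\item[(b)] If $I \supseteq J$ are dense flats then $n_I/r_I \leq n_J/r_J$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $J=0$. If $W$ is reducible, the roots fall into two orthogonal families and $J$ is not dense. A solid flat is dense, so for (a) it remains to show that $J$ is solid when $W$ is irreducible.

Let $v_1,v_2$ be non-zero vectors and let $R_i$ be the set of roots not orthogonal to $v_i$. We must show that $R_1 \cap R_2 \neq \emptyset$, so suppose otherwise. A reflection either has its root in $R_i$, or fixes $v_i$ and permutes $R_i$. In both cases it preserves the span of $R_i$, which is therefore all of $V$. So we can choose $\rho_1 \in R_1$ and $\rho_2 \in R_2$ that are not orthogonal. A reflection with root $\rho_2$ sends $\rho_1$ to a root $\rho_1+c\rho_2$ with $c \neq 0$. As $\rho_1 \perp v_2$ and $\rho_2 \perp v_1$, this root lies in $R_1 \cap R_2$, a contradiction.

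For (b), let $p_H$ be the orthogonal projection onto $H^\perp$. By Schur's lemma and taking traces, $\sum_{H \in \A_X} p_H$ acts on $X^\perp$ as the scalar $n_X/r_X$ whenever $X$ is dense. The $p_H$ are positive semidefinite and $\A_I \subseteq \A_J$, so evaluating both sums on a vector of $I^\perp$ gives the inequality.
\end{proof}

\section{Calculation of $b_f$}

\subsection{The upper bound} We prove part (a) of Theorem \ref{bounds}. Let $\pi:Y \setminus D_\infty \to V$ be the blow-up map and put $F=f \circ \pi$. For $k \geq 0$ let $\mathcal{N}_k$ be the right $\DD_{Y \setminus D_\infty}[s]$-module generated by $F^{s+k}\pi^*dx$ inside $\Omega^n[F^{-1},s]F^s$.

Near a point lying on $D_X$ precisely for $X$ in a nested set $S$, there are \'etale coordinates in which $F=\prod_{X \in S} z_X^{n_X}$ and $\pi^*dx$ is a unit times $\prod z_X^{r_X-1}dz$. Differentiating $kn_X$ times with respect to each $z_X$ shows that $B_k(s)\mathcal{N}_0 \subseteq \mathcal{N}_k$, where
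$$B_k(s)=\lcm_{S \ \mathrm{nested}} \ \prod_{X \in S} \prod_{j=0}^{kn_X-1}(n_Xs+r_X+j).$$

Let $M_k$ be the image of the direct image $\mathcal{H}^0\pi_+\mathcal{N}_k$ in $\CC[V][f^{-1},s]f^s$, where we use $dx$ to pass from right to left modules. The generator of $\mathcal{N}_0$ defines a section of $\mathcal{H}^0\pi_+\mathcal{N}_0$ with image $f^s$, so $B_k(s)f^s \in M_k$. Since $\pi$ is proper, $M_0$ is finitely generated over $\DD[s]$ and hence lies in $\DD[s]f^{s-k_0}$ for some $k_0$. The substitution $s \mapsto s+k$ carries $M_0$ to $M_k$, so $M_k \subseteq \DD[s]f^{s+1}$ for $k=k_0+1$.

Thus $b_f$ divides $B_k$. A flat $X$ contributes the root $-\alpha$ to the inner product above only if it is $\alpha$-resonant, and then only once. This proves (a).

\subsection{The positive cone} From here to the end of \ref{lower} we fix $\alpha$ and a non-empty nested set $S$ as in part (b) of Theorem \ref{bounds}, and put $m=|S|$. By \ref{bfunction} we may replace $\A$ by its localization at the intersection of the members of $S$. So we assume that $0$ is a flat and that its components belong to $S$. The sets $\A_J^\circ$ for $J \in S$ then partition $\A$.

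Let $\Lambda$ be the affine space of all $u \in \CC^\A$ with
$$r_X+u(X)=0 \quad \hbox{for all $X \in S$.}$$
Note that $|u|=-n$ on $\Lambda$. We need two points of $\Lambda$, one related to $b_f$ and one in the positive cone.

For each $J \in S$ the number $\alpha(n_J-n_{J^+})-(r_J-r_{J^+})$ is a non-negative integer. Choose non-negative integers $k_H$ for $H \in \A_J^\circ$ having this sum. Then \eqref{partition} shows that
\begin{equation} \label{point}
k-\alpha\one \in \Lambda.
\end{equation}

\begin{lemma} \label{cone}
There is a rational point $u^\circ \in \Lambda$ such that $r_X+u^\circ(X)$ is positive and not an integer for every dense flat $X \notin S$.
\end{lemma}
\begin{proof}
For $J \in S$, the forms $\ell_H$ with $H \in \A_J^\circ$ restrict to non-zero forms on $J^+/J$ that span its dual. We claim that this family is connected. If $J^+=V$ this holds because $J$ is dense. Otherwise a splitting of the family would give $v_1,v_2 \in J^+ \setminus J$ such that each member of $\A_J^\circ$ contains one of them. The members of $\A_{J^+}$ contain both, so this contradicts the solidity of $J$.

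Let $\mathcal{B}$ be the collection of sets $B=\bigsqcup_{J \in S} B_J$, where $B_J \subseteq \A_J^\circ$ indexes a basis of $(J^+/J)^*$. By induction from the largest members of $S$, each such $B$ indexes a basis of $V^*$. Hence $|B \cap \A_X| \leq r_X$ for all flats $X$, with equality for $X \in S$ by \eqref{partition}.

Now let $X \notin S$ be dense. We show that $|B \cap \A_X|$ is not constant on $\mathcal{B}$. The members of $S$ contained in $X$ form a non-empty chain; let $J$ be the largest. The set $\A_X$ meets $\A_J^\circ$, since otherwise $X$ would contain a component of $J^+$. It does not contain $\A_J^\circ$. Indeed, for $J^+=V$ that would force $X=J$, and for $J^+ \neq V$ vectors $v_1 \in X \setminus J$ and $v_2 \in J^+ \setminus J$ would contradict solidity. If a subset of a family of forms meets all bases in the same number of elements, then its rank and the rank of its complement add up to the total rank. By connectedness, $|B_J \cap \A_X|$ is therefore not constant, as required.

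Take $u^\circ=-\sum_B c_B\one_B$, where $\one_B$ is the indicator vector of $B$ and the $c_B$ are positive rational numbers with sum $1$. Then $u^\circ \in \Lambda$. For dense $X \notin S$ the number $r_X+u^\circ(X)$ is positive, bounded, and a non-constant affine function of the $c_B$. For general $c_B$ none of these numbers is an integer.
\end{proof}

\subsection{Lattices} Define divisors
$$E=D_1-nD_\infty+\sum_X \big(r_X-\lfloor r_X+u^\circ(X) \rfloor\big)D_X, \qquad E_T=E+\sum_{X \in T} D_X \quad \hbox{for $T \subseteq S$.}$$
The exponents of $K_{u^\circ}(E)$ are $0$ along $D_X$ for $X \in S$. Along all other components of $D$ they lie in $(0,1)$, and along $D_1$ and $D_\infty$ they are $\frac12$. By \eqref{volume} and the positivity in Lemma \ref{cone}, $dx$ is a global section of $\Omega_Y^n(\log D)(-E)$.

Given $T \subseteq S$, the linear independence noted in \ref{nested} lets us perturb $u^\circ$ to a nearby rational point $u$ at which $r_X+u(X)$ is negative for $X \in T$ and positive for $X \in S \setminus T$. All exponents of $K_u(E_T)$ then lie in $(0,1)$. So \eqref{root} and Theorem \ref{vanishing} give
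\begin{equation} \label{parity}
H^q(Y,\Omega_Y^p(\log D)(-E_T))=0 \quad \hbox{for $p+q \neq n$.}
\end{equation}
This statement does not involve $u$. Hence for \emph{every} $\CC$-algebra $R$ and \emph{every} $u \in R^\A$, the spectral sequence of the filtration of $K_u(E_T)$ by form degree is concentrated in total degree $n$ and degenerates. It follows that $\HH^n(K_u(E_T))$ is a free $R$-module of finite rank whose formation commutes with base change.

We apply this near the point \eqref{point}. Let $R$ be the local ring at the origin of $\CC^S$, with coordinates $t_X$ and maximal ideal $\m$. The map $u \mapsto (u(X))_{X \in S}$ is surjective and sends $\one$ to $(n_X)_{X \in S}$. Choose a linear section $v$ of it that sends $(n_X)_{X \in S}$ back to $\one$, and put
$$u=k-\alpha\one+v(t) \in R^\A, \qquad L_T=\HH^n(K_u(E_T)).$$
For $X \in S \setminus T$ the exponent of $K_u(E_T)$ along $D_X$ is $t_X$. By Lemma \ref{homotopy} and freeness, the natural maps between the $L_T$ are injective, and
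\begin{equation} \label{cube}
t_XL_T \subseteq L_{T \cup \{X\}} \subseteq L_T \quad \hbox{for $X \in S \setminus T$.}
\end{equation}
Let $\sigma \in L_\emptyset$ be the class of $dx$.

\begin{lemma} \label{residue}
The class $\sigma$ does not lie in $\m L_\emptyset+\sum_{X \in S} L_{\{X\}}$.
\end{lemma}
\begin{proof}
Specialize to $t=0$, so that $u=k-\alpha\one$. Let $Z=\bigcap_{X \in S} D_X$, a smooth projective variety of dimension $n-m$. Let $D'$ be the sum of the other components of $D$, and let $\Delta=D' \cap Z$. The exponents along the $D_X$ with $X \in S$ now vanish, so the connection $\nabla_u$ on $\OO_Y(-E)$ has poles only along $D'$. It restricts to $Z$ and defines a complex
$$K_Z=\Omega_Z^\bullet(\log \Delta) \otimes \OO_Y(-E)|_Z.$$
The iterated Poincar\'e residue is a map of complexes $K_u(E) \to K_Z[-m]$ that vanishes on $K_u(E+D_X)$ for each $X \in S$. So it suffices to show that the residue of $dx$ has non-zero class in $\HH^{n-m}(K_Z)$.

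By \eqref{volume}, $dx$ generates $\Omega_Y^n(\log D)(-E)$ away from $D'$. Its residue is therefore a non-zero global section of the top term of $K_Z$. Now take \eqref{root} at the point $u^\circ$ and restrict it to $Z$. The divisors $D_X$ with $X \in S$ have coefficient $0$ there, the other exponents lie in $(0,1)$, and $Z \setminus \Delta$ is affine by \ref{model}. Theorem \ref{vanishing} shows that the spectral sequence of $K_Z$ is concentrated in total degree $n-m$. Hence the global sections of the top term inject into $\HH^{n-m}(K_Z)$.
\end{proof}

\subsection{From residues to poles} Several nested sets may pass through the same point of the parameter space, and their contributions to a pole could in principle cancel. We avoid this by working only with the lattices \eqref{cube}, to which the next lemma applies. Write $[m]=\{1,\dots,m\}$.

\begin{lemma} \label{algebra}
Let $(R,\m)$ be the local ring of $\CC^m$ at the origin, with coordinates $t_1,\dots,t_m$. Let $L_T$, for $T \subseteq [m]$, be free $R$-modules of finite rank with $t_iL_T \subseteq L_{T \cup \{i\}} \subseteq L_T$ for $i \notin T$. If $\sigma \in L_\emptyset$ does not lie in $\m L_\emptyset+\sum_i L_{\{i\}}$, then $t_1 \cdots t_m\sigma \notin \m L_{[m]}$.
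\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Put $R'=R/t_mR$. If $M' \subseteq M$ are free $R$-modules of finite rank with $t_mM \subseteq M'$, then $M/M'$ has projective dimension at most one over $R$. By the Auslander--Buchsbaum formula it is free over $R'$.

So for $T \subseteq [m-1]$ the module $L'_T=L_T/L_{T \cup \{m\}}$ is free over $R'$. For $i \in [m-1] \setminus T$ we have the natural map $L'_{T \cup \{i\}} \to L'_T$, and multiplication by $t_i$ induces a map in the opposite direction. Both composites equal $t_i$. The natural map is therefore injective, and the $L'_T$ satisfy the hypotheses of the lemma over $R'$. By induction, the image of $w=t_1 \cdots t_{m-1}\sigma$ in $L'_{[m-1]}$ is not in $\m L'_{[m-1]}$.

Multiplication by $t_m$ gives an exact sequence
$$0 \longrightarrow L_{[m-1]}/L_{[m]} \longrightarrow L_{[m]}/t_mL_{[m]} \longrightarrow L_{[m]}/t_mL_{[m-1]} \longrightarrow 0.$$
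Its last term is free over $R'$ by the first paragraph, so it splits. Hence $t_mw \notin \m L_{[m]}$.
\end{proof}

\subsection{The lower bound} \label{lower} We can now prove part (b) of Theorem \ref{bounds}. Put $\epsilon=s+\alpha$, let $O$ be the localization of $\CC[s]$ at $\epsilon=0$, and specialize $R \to O$ by $t_X \mapsto n_X\epsilon$. By the choice of $v$ we then have $u=k+s\one$, so
$$\Phi_u=g \, (1-\lambda)^{-1/2}f^s \quad \hbox{with the polynomial $g=\prod \ell_H^{k_H}$.}$$

Write $L_T^O=L_T \otimes_R O$. Over the field $\CC(s)$, no exponent of any complex $K_u(E')$ is zero. Allowing poles of higher and higher order and applying Lemma \ref{homotopy}, we find that each $L_T^O \otimes \CC(s)$ is the top cohomology $\mathsf{H}$ of the complex of algebraic forms on $U$ with coefficients in $\CC(s)$ and differential $\nabla_u$. Being free, the $L_T^O$ embed in $\mathsf{H}$. Lemmas \ref{residue} and \ref{algebra} show that $\epsilon^m\sigma$ lies in $L_S^O$ but not in $\epsilon L_S^O$. Therefore
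\begin{equation} \label{pole}
\epsilon^j\sigma \notin L_S^O \quad \hbox{for $j<m$.}
\end{equation}

On the other hand, for each $N \geq 1$ there is $P \in \DD[s]$ with
$$Pf^{s+N}=b^{(N)}(s)f^s, \quad \hbox{where $b^{(N)}(s)=b_f(s)b_f(s+1) \cdots b_f(s+N-1)$.}$$
Since $\alpha \leq 1$ and the roots of $b_f$ are negative, $b^{(N)}$ is $\epsilon^\mu$ times a unit of $O$. The formal adjoint of $P$ sends $g(1-\lambda)^{-1/2}$ to $h(1-\lambda)^{-1/2-M}$ for some $h \in \CC[V][s]$ and some integer $M \geq 0$. Integration by parts gives
$$b^{(N)}(s)\,\sigma=[\eta] \quad \hbox{in $\mathsf{H}$,} \qquad \hbox{where $\eta=h f^N g^{-1}(1-\lambda)^{-M}dx$.}$$
As a logarithmic form, $\eta$ has order at least $Nn_X-k(X)+r_X$ along $D_X$. For large $N$ it is therefore a global section of the top term of $K_u(E_S-M'(D_1+D_\infty))$ for some $M'$.

Modulo $\epsilon$, the exponents along $D_1$ and $D_\infty$ are halves of odd integers, whatever the coefficients of these two divisors. They are thus units of $O$, and by Lemma \ref{homotopy} the extra poles along $D_1$ and $D_\infty$ do not change the hypercohomology. So $[\eta] \in L_S^O$, which means that $\epsilon^\mu\sigma \in L_S^O$. Comparison with \eqref{pole} gives $\mu \geq m$, proving (b).

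If $S$ consists of a single $\alpha$-resonant flat, the conditions in (b) are empty. Together with (a), this proves the last sentence of Theorem \ref{bounds}. \qed

\subsection{Reflection arrangements} We prove Theorem \ref{main}. Let $0<\alpha \leq 1$, let $S$ be a nested set of $\alpha$-resonant flats, and let $J \in S$. By Lemma \ref{reflection}(a), $J$ is solid. Applying Lemma \ref{reflection}(b) to the components of $J^+$ gives $n_{J^+} \leq (n_J/r_J)r_{J^+}$, and hence
$$\alpha(n_J-n_{J^+}) \geq \frac{\alpha n_J}{r_J}(r_J-r_{J^+}) \geq r_J-r_{J^+}.$$
So by Theorem \ref{bounds} the multiplicity of $-\alpha$ in $b_W$ equals the largest size of a nested set of $\alpha$-resonant flats.

The roots of $\beta_{r_X,n_X}$ are simple, and for $\alpha \leq 1$ the number $-\alpha$ is one of them exactly when $X$ is $\alpha$-resonant. The two sides of the first formula in Theorem \ref{main} therefore have the same roots in $[-1,0)$, with the same multiplicities. Both sides are monic with negative rational roots, and both are invariant up to sign under $s \mapsto -s-2$, the left side by \eqref{symmetry}. Hence they are equal.

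A nested set for $W_1 \times W_2$ is a union of a nested set for $W_1$ and one for $W_2$. If $W$ is irreducible, the flat $0$ may be added to any nested set, and the nested sets not containing $0$ are those of the proper parabolic subgroups. This gives the recursive form. \qed

\subsection{Symmetric groups} Let $b_n$ be the Bernstein--Sato polynomial of $\prod_{1 \leq i<j \leq n}(x_i-x_j)$, with $b_1=1$. The group $S_n$ has rank $n-1$ and $\binom{n}{2}$ reflecting hyperplanes, and its parabolic subgroups are conjugate to Young subgroups. For $n \geq 2$, Theorem \ref{main} becomes
$$b_n(s)=\lcm_{\substack{\kappa \vdash n \\ \kappa \neq (n)}}\big(b_{\kappa_1}(s)b_{\kappa_2}(s)\cdots\big) \cdot \prod_{j=n-1}^{(n-1)^2}\left(s+\frac{j}{\binom{n}{2}}\right),$$
which is the conjecture of \cite{BaWa}. For example,
$$b_4(s)=(s+1)^3\left(s+\tfrac23\right)^2\left(s+\tfrac43\right)^2\left(s+\tfrac12\right)\left(s+\tfrac32\right)\left(s+\tfrac56\right)\left(s+\tfrac76\right).$$
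Reducible parabolic subgroups do matter: $-5/6$ is a simple root of $b_n$ for $4 \leq n \leq 7$, and the subgroup $S_4 \times S_4$ makes it a double root of $b_8$.

\subsection{The groups $G(r,1,n)$} Fix $r \geq 2$ and let $c_n$ be the polynomial $b_W$ for $W=G(r,1,n)$, with $c_0=1$. There are $N=n+r\binom{n}{2}$ reflecting hyperplanes, and each maximal parabolic subgroup is conjugate to some $S_k \times G(r,1,n-k)$. Hence
$$c_n=\beta_{n,N} \cdot \lcm_{1 \leq k \leq n}(b_kc_{n-k}).$$
The case $r=2$ is the Coxeter arrangement of type $B_n$.

\subsection{Exceptional groups} For an exceptional group the recursion needs only the list of parabolic subgroups, which is in \cite[Appendix C]{OrTe}. An irreducible group of rank two with $N$ reflecting hyperplanes has $b_W=(s+1)\beta_{2,N}$. The exceptional groups of rank three give the following polynomials.
\[
\begin{array}{|c|l|}
\hline
W & b_W(s) \\
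\hline
G_{23}=H_3 & (s+1) \cdot \lcm(\beta_{2,3},\beta_{2,5}) \cdot \beta_{3,15} \\
G_{24} & (s+1) \cdot \lcm(\beta_{2,3},\beta_{2,4}) \cdot \beta_{3,21} \\
G_{25} & (s+1) \cdot \beta_{2,4} \cdot \beta_{3,12} \\
G_{26} & (s+1) \cdot \lcm(\beta_{2,4},\beta_{2,5}) \cdot \beta_{3,21} \\
G_{27} & (s+1) \cdot \lcm(\beta_{2,3},\beta_{2,4},\beta_{2,5}) \cdot \beta_{3,45} \\
\hline
\end{array}
\]

\end{document}
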